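# The Coulomb gas formula for conformal loop ensembles

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $\kappa\in(4,8)$ and any number of points on the sphere, we prove that the electric correlation functions of $\mathrm{CLE}_\kappa$ are those of compactified imaginary Liouville theory at $\beta^2=\kappa$. They are Dotsenko–Fateev integrals, with an explicit field normalisation and an explicit positive cosmological constant.

## 1. Introduction

Guillarmou, Kupiainen and Rhodes [GKR] constructed compactified imaginary Liouville theory (CILT). Its physical motivation is the conjecture, going back to Nienhuis [Ni] and Kondev [Ko], that it describes critical loop models. We prove the continuum form of this conjecture for electric operators on the sphere and all non-simple conformal loop ensembles. These include $\mathrm{CLE}_6$ and $\mathrm{CLE}_{16/3}$, the scaling limits of critical percolation and of the FK-Ising model.

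### 1.1 The theorem

Fix $\kappa\in(4,8)$ and set
$$t=\frac4\kappa,\qquad q=\frac{1-t}2,\qquad n=2\cos2\pi q,\qquad \lambda(a)=\frac\kappa2a(a-2q),\qquad w(a)=\frac{\cos2\pi(a-q)}{\cos2\pi q}.$$
Take $N\ge3$ distinct points $z_j\in\mathbb C$ with real charges $a_j$ such that
$$|a_j-q|<\tfrac14,\qquad \sum_ja_j+\ell=2q\quad\text{for some }\ell\in\mathbb Z.\tag{1.1}$$

Consider nested $\mathrm{CLE}_\kappa$ on the sphere. For a loop $\gamma$, let $a_\gamma$ be the total charge of the points it winds around. The weight $w(a_\gamma)$ changes its fugacity from $n$ to $2\cos2\pi(a_\gamma-q)$. By (1.1), both sides of $\gamma$ give the same weight.

The loops separating $z_j$ from all the other points form a nested sequence shrinking to $z_j$. Let $\gamma_j$ be the first of them, and $D_j$ the component of its complement containing $z_j$. Define
$$F(z;a)=\mathbb E\Big[\prod_\gamma w(a_\gamma)\prod_{j=1}^N\mathrm{CR}(z_j,D_j)^{-\lambda(a_j)}\Big].\tag{1.2}$$
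The first product runs over $\gamma_1,\dots,\gamma_N$ and the loops with at least two marked points on each side. The conformal radii are the usual renormalisation of the weights of the remaining small loops; see (2.1).

**Theorem 1.** *The expectation (1.2) converges absolutely. If $\ell<0$, then $F=0$. If $\ell\ge0$, then*
$$F(z;a)=\frac{\prod_j\mathcal N(a_j)}{\mathcal N(2q)}\prod_{i<j}|z_i-z_j|^{\kappa a_ia_j}\,\frac{(-\mu)^\ell}{\ell!}\int_{\mathbb C^\ell}\prod_{r,j}|x_r-z_j|^{\kappa a_j}\prod_{r<s}|x_r-x_s|^\kappa\prod_rd^2x_r,\tag{1.3}$$
*where*
$$\mathcal N(a)=\frac{\Gamma(\frac4\kappa)\,\Gamma(2-\frac\kappa4+\frac{\kappa a}2)}{\Gamma(2-\frac\kappa4)\,\Gamma(\frac4\kappa+2a)},\qquad \mu=\frac{2q\,\mathcal N(1)}\pi=-\frac{\kappa\,\Gamma(1+\frac\kappa4)}{4\pi\,\Gamma(1-\frac\kappa4)}>0.$$

Put $\beta=\sqrt\kappa$ and $\alpha_j=\beta a_j$. Then $\beta q=\frac\beta2-\frac2\beta=Q$ and $\lambda(a_j)=2\Delta_{\alpha_j}$ in the notation of [GKR]. In CILT the zero mode integral keeps only the term of order $\ell$ in the potential [GKR, §7]. Up to normalisation, that term is (1.3).

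The path integral in [GKR] is constructed for $\beta^2<2$. The integrals also converge at $\beta^2=\kappa$, and they are what we mean by CILT correlations there. The dictionary suggested in [GKR] corresponds to $\beta^2=16/\kappa$. That value has the same central charge, but the potential we find is the one with $\beta^2=\kappa$.

We do not treat $\kappa\le4$, magnetic operators or higher genus, and we prove no new convergence of lattice models.

### 1.2 Previous results

- Schramm, Sheffield and Wilson [SSW] solved the case of one point in a disc.
- Ang, Cai, Sun and Wu [ACSW] proved the imaginary DOZZ formula for three points on the sphere, without a neutrality condition.
- Two-point functions in the disc were recently derived in [JSW, CJSW]. Four-point functions on the sphere are studied by physics methods in [NRJ, L].
- Duminil-Copin, Kozlowski, Lammers and Manolescu [DKLM] proved convergence of the six-vertex model to the free field. This gives a lattice counterpart of the case $\ell=0$ for cluster weights in $[1,4]$.
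- At $\kappa=4$, Gaussian formulas follow from the coupling of CLE with the free field.
- The Virasoro structure of CILT itself is developed in [V].

To my knowledge, no formula for a general number of bulk points was known for CLE with generic $\kappa$, even when $\ell=0$. Nor had the Liouville potential, which gives the terms $\ell\ge1$, been derived from the loops. Every $\ell\in\mathbb Z$ occurs in (1.1) once $N$ is large.

### 1.3 Method

We explore the loops outside a simply connected region and orient the unfinished strands, following Baxter, Kelland and Wu [BKW]. The conditional expectation of one insertion is then an explicit contour integral. This remains true for two insertions if one of them has the degenerate charge $t/2$. The integrals are of the kind used in [DF, Du, KP].

It follows that, up to an explicit factor, the degenerate insertion depends on its position through a *polynomial of degree at most $\ell$*. This settles $\ell\le0$. The argument is a continuum relative of Smirnov's holomorphic observables [Sm] and of their use in [CHI]. The same integrals satisfy the Liouville equation, and Gauss's law then gives an induction on $\ell$.

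## 2. Known results used

Put $h=\frac12\lambda(t/2)=\frac{6-\kappa}{2\kappa}$, and let $B=\mathrm B(1-t,2t-1)$, where $\mathrm B$ is the beta function. Constants are locally uniform in the charges.

**(T1) Nested loops** [She, SSW, GMQ]. CLE on the sphere is Möbius invariant. When the loops around a point are revealed from the outside, the components inside the current loop contain independent CLEs. If $\rho$ is the conformal radius at $0$ cut out by the first loop around $0$ in $\mathbb D$, then
$$w(a)\,\mathbb E[\rho^{-\lambda(a)}]=1\qquad(|\operatorname{Re}a-q|<\tfrac14).\tag{2.1}$$
So $\mathbb E\rho^{-\theta}<\infty$ for $\theta<\lambda_1:=\lambda(q+\frac14)$.

For real $a$, tilting each step by (2.1) gives another i.i.d. sequence of uniformised loops, so the nested loops still shrink to a point. By optional stopping we may therefore replace $\gamma_j$ in (1.2) by the first loop of its sequence contained in a given neighbourhood of $z_j$. Each loop added to the product receives the weight $w(a_j)$. For the same reason, adding a point of charge $0$ does not change $F$.

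**(T2) One-point estimate** [Be]. Chordal $\mathrm{SLE}_\kappa$ in $D$ comes within $\varepsilon\operatorname{dist}(z,\partial D)$ of $z$ with probability at most $C\varepsilon^{\lambda_2}$. Here $\lambda_2=1-\kappa/8>\max(\lambda_1,2h)$.

**(T3) Multiple SLE** [Zh, FLPW]. Let $\pi$ be a planar pairing of boundary points $x_1,\dots,x_{2k}$. Sample its chords successively. Each is an $\mathrm{SLE}_\kappa$ in the component left by the earlier ones, weighted by the $h$-th power of the boundary Poisson kernel there. The kernel is normalised as $|x-x'|^{-2}$ in $\mathbb H$, and the weight is $0$ if the endpoints have been separated.

The resulting measure $\nu_\pi$ does not depend on the order. Its mass $Z_\pi$ is finite, is covariant with weight $h$, and solves the BPZ equations. Let $\nu=\sum_\pi\nu_\pi$ and $Z=\sum_\pi Z_\pi$. Under $\nu/Z$, the chord from $x_1$ has Loewner drift $\kappa\partial_1\log Z$ until it disconnects marked points. The domain Markov property holds: once it has cut the domain in two, the remaining chords in the two pieces are independent, each family with law $\nu/Z$.

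Let $L(\pi)$ be the number of loops that $\pi$ forms with the pairing $\{1,2\},\{3,4\},\dots$. In $\mathbb H$,
$$I:=\sum_\pi n^{L(\pi)}Z_\pi=B^{-k}\int_{\prod_r(x_{2r-1},x_{2r})}\prod_{i<j}|x_i-x_j|^{t/2}\prod_{i,r}|x_i-y_r|^{-t}\prod_{r<s}|y_r-y_s|^{2t}\,dy.\tag{2.2}$$

**(T4) Partial exploration** [AMY]. Let $U\Subset V$ be Jordan domains. Reveal the maximal arcs of loops that meet $V^c$ and avoid $U$. The remaining component $O\supset U$ has $2k$ marked points, paired from outside by the revealed arcs. The configuration in $O$ is a multichordal CLE: it consists of $k$ chords, with independent CLEs in their complement. This result transfers from domains to the sphere by conditioning on a large loop.

The law of the chords is the unique one invariant under resampling any two of them with the hook-up probabilities of [MW]. This law is proportional to $n^{\#\mathrm{loops}}\nu$. Indeed, sample the two chords last in (T3). Their conditional law is then proportional to $n^{\#\mathrm{loops}}\nu$ with $k=2$, which is the law of [MW].

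**(T5) Space-filling SLE** [MS, GMQ]. CLE can be coupled with a whole-plane space-filling $\mathrm{SLE}_\kappa$ curve $\eta$. This curve traces each loop in order, pausing to fill the regions it cuts off. It is determined by a whole-plane free field $\mathsf h$, defined modulo a fixed period.

Let $K(z,r)$ count the crossings of $\{r<|\cdot-z|<2r\}$ by $\eta$. It is determined by $\mathsf h$ on the ball $B_{3r}(z)$ [GMS, Lemma 2.4], and its law does not depend on $(z,r)$. It has all moments, because with superpolynomially high probability as $\varepsilon\to0$ every crossing fills a ball of radius $\varepsilon$ [GHM, Proposition 3.4].

## 3. Counting strands

**Lemma 3.1.** *Fix $\delta>0$. Let $K$ be the maximal number of non-overlapping arcs of CLE loops with spherical diameter at least $\delta$. Then $\mathbb E[K^{CK}]<\infty$ for every $C$.*

*Proof.* By covering and Möbius invariance, it suffices to count arcs crossing a fixed round annulus. The time intervals that $\eta$ spends on two such arcs are nested or disjoint. Mark a point of each arc on the middle circle. Between two consecutive marked points, $\eta$ must reach the boundary of the annulus. So it suffices to bound the number $K'$ of crossings of a fixed round annulus by $\eta$.

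We first show that, if the balls $B_{5r}(z_b)$ for $b\in\mathcal B$ are disjoint, then
$$\mathbb P[K(z_b,r)\ge T\text{ for all }b]\le\epsilon(T)^{|\mathcal B|},\tag{3.1}$$
where $\epsilon(T)$ decays faster than any power.

Write $\mathsf h=\sum_b\mathsf h_b+\mathsf g$, with independent zero-boundary fields $\mathsf h_b$ in these balls and $\mathsf g$ harmonic in them. Let $e_b$ be the Dirichlet energy of $\mathsf g$ in $B_{4r}(z_b)$. Modulo the period, $\mathsf g$ agrees on $B_{3r}(z_b)$ with a function supported in $B_{5r}(z_b)$ of energy at most $C(1+e_b)$. The Cameron–Martin formula and Hölder's inequality give, for $s\in(0,\frac12)$,
$$\mathbb P[K(z_b,r)\ge T\mid\mathsf g]\le p^se^{Cs(1+e_b)},$$
where $p$ is the probability of the same event for $\mathsf h_b$. The reverse comparison, on the event $e_b\le C$, gives $p\le C\,\mathbb P[K(0,1)\ge T]^{1/2}$.

The sum $\sum_be_b$ is the squared norm of a Gaussian vector. Its covariance has trace at most $C|\mathcal B|$. It has bounded operator norm, because $\mathsf g$ is an orthogonal projection of $\mathsf h$ for the Dirichlet inner product. So $\mathbb E\exp(Cs\sum_b e_b)\le C^{|\mathcal B|}$ for small $s$. Conditional independence given $\mathsf g$ proves (3.1).

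Now take $m$ concentric circles in the annulus, $10r$ apart, with $r=c/m$. Cover each by at most $C_0m$ evenly spaced balls of radius $r$. Suppose $K'\ge2C_0T_0m$. On each circle, the values $K(z_b,r)\ge T_0$ then sum to at least $C_0T_0m$. Hence, for some $T\in T_02^{\mathbb N}$, there are $j_T=\lceil cm/T^2\rceil$ balls on that circle with $K(z_b,r)\ge T$ and disjoint $B_{5r}(z_b)$. A union bound and (3.1) give
$$\mathbb P[K'\ge2C_0T_0m]\le\Big(\sum_T\big(CT^2\epsilon(T)\big)^{j_T}\Big)^m.$$
Fix $T_0$ so that $CT^2\epsilon(T)\le\frac12$ for $T\ge T_0$. Splitting the sum at $T=m^{1/4}$ shows that it is $O(m^{-A})$ for every $A$. ∎

From now on, for configurations with $2k$ boundary points, $\lesssim$ and $\asymp$ allow a factor $(k+2)^{C(k+1)}$.

## 4. Ray integrals

### 4.1 Definition

Call a complex charge $a$ *admissible* if $\operatorname{Re}a>\frac12-t$. This includes the range in (1.1).

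Let $D$ be simply connected, with boundary points $x_1,\dots,x_{2k}$ and an interior point $z$ of admissible charge $a$. There may be a second interior point $u$, which in this section has charge $t/2$. Map $(D,z)$ to $(\mathbb D,0)$ and write $x_j=e^{i\vartheta_j}$ and $u=e^{i\xi}$. The numbers $\vartheta_1<\dots<\vartheta_{2k}$ and $\operatorname{Re}\xi$ lie in an interval of length $2\pi$, whose endpoint we call the *base point*.

The *legs* are the points $\vartheta_j$, together with $\xi$ and $\bar\xi$ if $u$ is present. Let $\sigma\in\{\pm1\}^{2k}$ be *balanced*, meaning $\sum_j\sigma_j=0$. Hang a downward vertical ray from each $\vartheta_j$ with $\sigma_j=-1$, and one from $\bar\xi$. Each of the $m$ rays carries an integration variable $y$. Give each leg the number $e=1$ and each variable the number $e=-2$, so that $\sum e=0$.

For two of these points with $\operatorname{Re}\zeta<\operatorname{Re}\zeta'$, put $S=2\sin\frac{\zeta'-\zeta}2$, which has positive real part. For two points on the same vertical, let $S$ be the modulus of this expression. Away from the *walls* $\operatorname{Re}\xi=\vartheta_j$, define
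$$\tilde\Phi_\sigma=B^{-m}\int\prod_{\rm pairs}S^{tee'/2}\,\exp\Big(i(a-q)\sum e\zeta\Big)\prod|dy|,\qquad\Phi_\sigma=\exp\Big(-i\pi t\sum_{\vartheta_j<\operatorname{Re}\xi}\sigma_j\Big)\tilde\Phi_\sigma.\tag{4.1}$$
Without $u$, the prefactor is $1$. We transport $\Phi_\sigma$ to $D$ with scaling dimensions $h$ at $x_j$, $\lambda(a)$ at $z$, and $2h$ at $u$. The boundary factors cancel in $\Phi_\sigma/Z$.

In any Möbius coordinate, the integrand is, up to a locally constant factor, the Coulomb gas product $\prod(p-p')^{2cc'/t}$. The charges $c$ are $te/2$ at legs and variables, $a$ at $z$, and $2q-a$ at the mirror image of $z$.

For $0<\operatorname{Re}\zeta<2\pi$ we have $2\sin\frac\zeta2=\mp ie^{\pm i\zeta/2}(1-e^{\mp i\zeta})$. Apply this to the pairs involving $\xi$, $\bar\xi$ and the variable $\bar\xi-i\log s$. The powers of $i$ cancel the prefactor in (4.1). We find that, in $\mathbb D$, $\Phi_\sigma(z,u)$ is the value at $v=u$ of $(u\bar v)^a\Psi_\sigma(u,\bar v)$, where
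$$\Psi_\sigma=\frac{(1-u\bar v)^{t/2}}B\int_1^\infty\frac{s^{-2a}\,ds}{(s-1)^t(s-u\bar v)^t}\Big\langle\prod_p\Big(1-\frac up\Big)^{\frac{te}2}(1-p\bar v)^{\frac{te}2}\Big(1-\frac{p\bar v}s\Big)^{-te}\Big\rangle.\tag{4.2}$$
Here $\langle\cdot\rangle$ means insertion into the integral (4.1) without $u$ and with charge $a+t/2$. The product runs over its legs and variables $p=e^{i\zeta}$, with principal branches.

### 4.2 Bounds and analytic structure

Work in $\mathbb D$. Let $X^+$ consist of the odd $x_j$ and $u$, and $X^-$ of the even $x_j$ and $1/\bar v$. Let $\mathfrak m$ be the maximum of $\prod|x-x'|^{-1}$ over matchings of $X^+$ with $X^-$. Write $\mathfrak m_0$ for the same quantity without $u,v$.

**Lemma 4.1.** *We have $Z\asymp\mathfrak m_0^{2h}$. Suppose $u,v$ stay away from $0$ and at bounded hyperbolic distance from each other. Then $\mathfrak m\asymp\mathfrak m_0/(1-|u|)$. The integral of the modulus of the integrand of $\Phi_\sigma$, with or without $u,v$, is $\lesssim\mathfrak m^{2h}$.*

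*Proof.* Let $\Delta(X,Y)=|\det(1/(x-y))|$. By Cauchy's formula, the modulus of the Coulomb gas product over legs and variables is
$$\Delta(X^+,Y)^t\,\Delta(X^-,Y)^t\,\Delta(X^+,X^-)^{-t/2}\le\Delta(X^+,X^-)^{-t/2}\sum\prod_y|x-y|^{-t}|x'-y|^{-t}.\tag{4.3}$$
The sum is over the $m!^2$ ways of assigning points $x\in X^+$ and $x'\in X^-$ bijectively to the variables. The remaining factors are at most $C^m\prod|y|^{-2\operatorname{Re}a}$. On any ray,
$$\int|x-y|^{-t}|x'-y|^{-t}|y|^{-2\operatorname{Re}a}|dy|\le C|x-x'|^{1-2t},$$
since $\frac12<t<1$ and $a$ is admissible. So the integral is $\lesssim\mathfrak m^{2t-1}\Delta(X^+,X^-)^{-t/2}$. The same bound applies to (2.2). As $2h=\frac{3t}2-1$, the upper bounds follow once $\Delta(X^+,X^-)\gtrsim\mathfrak m$.

First omit $u,v$, and move to $\mathbb H$ by covariance. Remove a closest pair $x_i,x_{i+1}$, at distance $d$, and use hats for the remaining configuration. Exchanging partners in a matching gives $\hat{\mathfrak m}_0\le d\,\mathfrak m_0\le3\hat{\mathfrak m}_0$. The $j$-th point on either side of the pair is at distance at least $jd$ from it. Since $\prod_{j\le2k}(1+C/j)\le(2k)^{C'}$, Cauchy's formula gives $d\,\Delta\ge(2k)^{-C}\hat\Delta$. Induction gives $\Delta\gtrsim\mathfrak m_0$.

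Adding $u$ and $1/\bar v$ multiplies both $\Delta$ and $\mathfrak m$ by a factor $\asymp(1-|u|)^{-1}$. This is because, on $\partial\mathbb D$, the distances $|x-u|$ and $|x-1/\bar v|$ are comparable and $|x-u||x'-u|\ge\frac12(1-|u|)|x-x'|$.

For the lower bound on $Z$, it suffices to show $I\ge(2k)^{-C}d^{-2h}\hat I$. If $(x_i,x_{i+1})$ is an integration interval, restrict its variable to the middle third. The resulting triple has $\sum e=0$, so its interaction with the other points is at least $(2k)^{-C}$ as above.

Otherwise $(x_i,x_{i+1})$ lies inside the interval of one variable $y$ of $\hat I$. Excluding $y\in(x_i,x_{i+1})$ costs a factor $(2k)^{-C}$, by comparison with $y\in(x_{i+1},x_{i+1}+d/2)$. Place the additional variable on the side of the pair opposite to $y$, at distance between $d/3$ and $2d/3$. The interaction of the triple with $y$ is at least $1$, and the other interactions are bounded as before. ∎

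**Lemma 4.2.**

(a) *$\Psi_\sigma$ is holomorphic in $(u,\bar v)\in\mathbb D^2$ and is $\lesssim Z$ on compact sets. With $\tau(a)=\mathrm B(1-t,2t+2a-1)/B$, at $u=v=z$ we have*
$$\Psi_\sigma=\tau(a)\,\Phi_\sigma(z;a+\tfrac t2),\qquad\partial_u\Psi_\sigma=\tau(a)\frac{t/2}{a+t/2}\,\partial_z\Phi_\sigma(z;a+\tfrac t2).\tag{4.4}$$
*These relations hold in any domain if $\Psi_\sigma$ is defined by dividing by $(u-z)^a(\bar v-\bar z)^a$.*

(b) *$\Phi_\sigma$ solves the BPZ equations at the $x_j$. Hence $\Phi_\sigma/Z$ is a local martingale when a chord is grown under $\nu/Z$.*

(c) *Moving the base point past $x_1$ multiplies $\Phi_\sigma$ by $\exp(2\pi i\sigma_1(a_{\rm tot}-q))$, where $a_{\rm tot}$ is the total interior charge.*

(d) *Let $c_\sigma=\prod_re^{i\pi q\sigma_{2r-1}}\mathbf 1_{\sigma_{2r}=-\sigma_{2r-1}}$. Then $\sum_\sigma c_\sigma\Phi_\sigma$ is the same integral with the boundary rays replaced by the intervals $(\vartheta_{2r-1},\vartheta_{2r})$.*

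*Proof.* (a) Holomorphy in $u$ is visible in (4.2). In $v$, a branch cut is met only when $r=p\bar v$ is real and greater than $1$ for some variable $p$. The two one-sided limits have phases $e^{\pm i\pi t}$ on $\{1<r<s\}$ and $e^{\mp i\pi t}$ on $\{1<s<r\}$. The rest of the integrand is symmetric in $r$ and $s$, so the limits agree. By Morera's theorem $\Psi_\sigma$ extends across the walls. The same argument with slightly complex $\vartheta_j$ gives joint analyticity.

For small $u,v$, the product in (4.2) is at most $C\prod|p|^t(1+|p-1/\bar v|^{-t})$, over the variables $p$. The factors $|p|^t$ turn the charge $a+t/2$ back into $a$. So $\Psi_\sigma$ is bounded by (4.3), and $v=0$ is removable. Lemma 4.1 and the maximum principle give the stated bound.

Letting $v\to0$ off the walls gives the first relation in (4.4), by dominated convergence. For the second, $\partial_u$ inserts $-\frac t2\sum e/p$ into $\langle\cdot\rangle$, while $\partial_z$ inserts $-(a+\frac t2)\sum e/p$. It is preserved by conformal maps because $\frac{t/2}{a+t/2}\lambda(a+\frac t2)=2h+a$.

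(b) The BPZ operator at a charge $t/2$ annihilates the Coulomb gas product. A variable has charge $-t$ and conformal weight $1$, so it contributes a total derivative [DF, Du]. Replacing a ray by a hairpin around its origin multiplies the integral by a non-zero constant. The total derivatives then integrate to zero, since the integrand decays exponentially at $-i\infty$.

(c) Replacing $\vartheta_1$ by $\vartheta_1+2\pi$ leaves every $S$ unchanged. The exponential and the prefactor in (4.1) give the stated factor.

(d) With the phases $c_\sigma$, the rays from $\vartheta_{2r-1}$ and $\vartheta_{2r}$ become $\int_{\vartheta_{2r-1}}^{-i\infty}-\int_{\vartheta_{2r}}^{-i\infty}$ of the integrand continued from the interval. Apply Cauchy's theorem, and continue analytically in $u$. ∎

### 4.3 Three identities

For legs in half-plane coordinates, define $\tilde\Phi^{\mathbb H}$ and $\Phi^{\mathbb H}$ by (4.1) with $S=\zeta'-\zeta$ and without the factor $\exp(i(a-q)\sum e\zeta)$.

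**Lemma 4.3.**

(a) *Hang $m+1$ rays from $2m$ legs. Let $\chi_r$ be the limiting phase, as $y_r\to-i\infty$, of the factors involving $y_r$. Then $\sum_r\chi_r\tilde\Phi^{\mathbb H}(\text{ray }r\text{ removed})=0$.*

(b) *At $a=0$, $\Phi_\sigma$ does not depend on $z$ and equals $\Phi^{\mathbb H}_\sigma$. We take this as the definition of $\Phi_\sigma$ when $z$ is absent.*

(c) *(Liouville equation.) Without $u$,*
$$\partial_z\partial_{\bar z}\partial_a\Phi_\sigma(z;a)\big|_{a=0}=-\kappa q\,\Phi_\sigma(z;1).\tag{4.5}$$

*Proof.* Let $E$ be the Coulomb gas product of legs $p_1,\dots,p_{2m}$ and variables $y_0,\dots,y_m$. Put
$$R(z)=\frac{\prod_i(z-p_i)}{\prod_r(z-y_r)^2},\qquad R_r=\lim_{z\to y_r}(z-y_r)^2R(z),\qquad G_r=ER_r,\qquad J_r=\frac{R'(z)}{R(z)}+\frac{2/t}{z-y_r}.$$
As a function of $y_r$, $E$ is proportional to $R_r^{-t}$. With $\partial_r=\partial/\partial y_r$, partial fractions therefore give
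$$ER(z)=\sum_r\Big[\frac{G_r}{(z-y_r)^2}+\frac{\partial_rG_r}{(1-t)(z-y_r)}\Big].$$
Since $R(z)=O(z^{-2})$, it follows that
$$\sum_r\partial_rG_r=0,\qquad\sum_r\partial_r(G_rJ_r)=\kappa q\,ER(z).\tag{4.6}$$
Also $G_r$ vanishes when $y_r$ is at a leg.

(a) Integrate the first identity over the rays cut at depth $L$. On the face where $y_r$ has depth $L$,
$$|G_r|\le C|E_r|\prod_{s\ne r}\big(L/|y_r-y_s|\big)^{2-2t},$$
where $E_r$ is the product without $y_r$. By (4.3), the region where another variable is deeper than $L/2$ contributes $O(L^{1-2t})$. Elsewhere $G_r\to\chi_rE_r$ with domination.

(b), (c) Work in $\mathbb H$, with $y_0=\bar z$ treated as independent of $z$. The rays now end at $y_0$, arriving from distinct directions. At $a=0$ the integrand is $G_0$, which does not involve $z$. For general $a$ it is
$$G_0\cdot\big[(z-y_0)^2R(z)/R_0\big]^a\,\big(-i(z-y_0)\big)^{-\lambda(a)}.$$
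So $\partial_z\partial_a$ at $a=0$ gives $G_0J_0$, and the integrand at $a=1$ is $-ER(z)$. By (4.6), independence of $z$ and (4.5) both follow from
$$\frac d{dy_0}\int G_0J_0\,dy_1\cdots dy_m=\int\sum_{r=0}^m\partial_r(G_rJ_r)\,dy_1\cdots dy_m,$$
together with the same formula for $J_r\equiv1$.

To prove this formula, end each contour at a fixed offset of length $\varepsilon$ from $y_0$. The difference of the two sides is the sum over $r$ of the integrals of $G_0J_0-G_rJ_r$, with $y_r$ at its endpoint. Write $d_s=|y_s-y_0|$ for the other variables. On that face,
$$|G_0|\le C\varepsilon^{2t-2}\prod_sd_s^{4t-2},\qquad\frac{G_r}{G_0}=1+O\Big(\varepsilon+\sum_s\frac\varepsilon{d_s}\Big),\qquad J_r-J_0=O(\varepsilon),$$
apart from integrable singularities at the legs. Since $t>\frac12$, the difference is $O(\varepsilon^{2t-1})$, locally uniformly in $y_0$.

Finally, letting $z\to i\infty$ at $a=0$ gives $\Phi_\sigma^{\mathbb H}$, with domination by (4.3). ∎

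### 4.4 Factorisation

**Lemma 4.4.** *Fix $k$, and keep $u$ away from $0$. Let a cluster $\mathcal C$ consist of an even number of consecutive boundary legs, possibly together with $\xi,\bar\xi$, and not straddle the base point. Suppose it lies within $\varepsilon$ of a real point $\vartheta$, the other legs are at distance at least $\delta$ from $\vartheta$ modulo $2\pi$, $\delta\le1$, and $\varepsilon/\delta\to0$. Then $\mathfrak m\asymp\mathfrak m_{\rm out}\mathfrak m_{\mathcal C}$ and*
$$\Phi_\sigma=\omega\,\Phi_{\sigma|\rm out}\,\Phi^{\mathbb H}_{\sigma|\mathcal C}+o(\mathfrak m^{2h}).$$
*The product is $0$ if $\sigma|\mathcal C$ is unbalanced. If $\xi\in\mathcal C$, then $\omega=\exp(-i\pi t\sum\sigma_j)$, summed over the points preceding $\mathcal C$. Otherwise $\omega=1$.*

*Proof.* If $\xi\notin\mathcal C$, we may assume that its horizontal distance from $\vartheta$ is at least $c\delta$. Otherwise shift both $\xi$ and $\bar\xi$ by $s\operatorname{Im}\xi$. The normalised error is holomorphic and bounded for small complex $s$, and tends to zero for an interval of real $s$. Vitali's theorem then applies.

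In (4.3), suppose a matching pairs a point of $\mathcal C$ with an outer point. It then has two such pairs of opposite types, and exchanging partners gains a factor $c\delta/\varepsilon$. So these terms are negligible, and $\mathfrak m\asymp\mathfrak m_{\rm out}\mathfrak m_{\mathcal C}$.

Let $M=(\delta/\varepsilon)^{1/3}$. For a variable assigned to a pair in $\mathcal C$, the region $|y-\vartheta|>M\varepsilon$ contributes $O(M^{1-2t})|x-x'|^{1-2t}$. For a variable assigned to an outer pair, the integrand on the rays of $\mathcal C$ is at most $C\delta^{-1}|x-x'|^{1-2t}$. Up to $o(\mathfrak m^{2h})$ we may therefore assume that:

- exactly $|\mathcal C|/2$ variables are *near*, that is, within $M\varepsilon$ of $\vartheta$;
- the others are *far*, at distance at least $\delta/M$;
- far variables on the rays of $\mathcal C$ are at least $M\varepsilon$ apart.

The cluster and the near variables have $\sum e=0$. So, up to a factor $1+o(1)$, the integrand is a cluster integrand times an outer integrand. Each far variable on a ray of $\mathcal C$ contributes a constant phase, and may be moved to the vertical through $\vartheta$.

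If $\mathcal C$ has fewer than $|\mathcal C|/2$ rays, this region is empty. If it has exactly that many, we get $\tilde\Phi_{\rm out}\tilde\Phi_{\mathcal C}^{\mathbb H}$, and the prefactor in (4.1) gives $\omega$.

If it has more, order the far variables on its rays by depth. Fix their depths, and fix the rays of all but the highest. The phases of the deeper variables do not depend on which remaining ray carries the highest one. Summing over that choice, and integrating the near variables, gives a multiple of the vanishing sum in Lemma 4.3(a). The restrictions on the integration regions are removed again by (4.3). ∎

## 5. The ray integrals are CLE expectations

Give a chord joining $x_i$ to $x_j$, with $i<j$, the weight
$$\mathbf 1_{\sigma_i=-\sigma_j}\exp\big(2\pi i\sigma_i(q/2-a_*)\big),\tag{5.1}$$
where $a_*$ is the charge on its side away from the base point. For at most two interior points $z,u$, with charges $a,a'$, put
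$$H_\sigma=\int\prod_{\rm chords}(\text{weight})\prod_\Omega F_\Omega\;d\nu.$$
Here $\Omega$ runs over the components of the complement of the chords. We set $F_\Omega=1$ if $\Omega$ contains no marked point, and $F_\Omega=\mathrm{CR}^{-\lambda}$ if it contains one. If it contains both, $F_\Omega(z,u)$ is the analogue of (1.2) for CLE in $\Omega$, where loops around both points have weight $w(a+a')$.

Let $\Lambda=\lambda_2$ if $\kappa\le6$, and $\Lambda=\lambda_1$ otherwise. Then $2h<\Lambda$. We will use the bound
$$\int\mathrm{CR}(z,\Omega)^{-\theta}d\nu\lesssim Z\,\mathrm{CR}(z,D)^{-\theta}\qquad(\theta<\Lambda).\tag{5.2}$$
For $\kappa\le6$ we have $h\ge0$. By monotonicity of the Poisson kernel, the marginal of each chord under $\nu_\pi$ is at most $\mathfrak m_0^{2h}$ times the SLE law. So (5.2) follows from (T2) and Lemma 4.1. The case $\kappa>6$ is proved in Corollary 5.2 and is not used before.

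**Proposition 5.1.** *Let $a\in[0,2q]$ and $a'=t/2$; either point may be absent. Define $H^\circ_\sigma$ like $H_\sigma$, but with $F_\Omega(z,u)$ replaced by the ray integral with $k=0$. Then $H^\circ_\sigma=\Phi_\sigma$.*

*Proof.* We induct on the total number of marked points. For $k=0$ the claim holds by definition, except when only $u$ is present. In that case a beta integral gives $\Phi^{\mathbb H}=(2\operatorname{Im}u)^{-2h}$. For $k=1$ without interior points, a beta integral gives $\Phi^{\mathbb H}_\sigma=e^{i\pi q\sigma_1}Z$.

In the other cases, grow the chord from $x_1$ until the first time $T$ at which it separates two of the other marked points. As $\kappa>4$, this happens before the chord ends. The marked points are then divided between two domains, each with fewer marked points. One of them contains the tip.

Let $M_s$ be $\Phi_\sigma/Z$ in the slit domain at time $s<T$. The hyperbolic distance between $z$ and $u$ increases with $s$. So Lemma 4.1 gives
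$$|M_s|\le C\,\mathrm{CR}_s(z)^{-\lambda(a)}\,\mathrm{CR}_s(u)^{-2h}.$$
Here $\lambda(a)\le0$. Thus $M$ is bounded if $\kappa\ge6$, and uniformly integrable by (5.2) if $\kappa<6$.

As $s\uparrow T$, the two groups of marked points are separated by a quadrilateral whose modulus tends to infinity. After uniformising at $z$, the group not containing $z$ is a cluster as in Lemma 4.4. If $z$ is absent, use an auxiliary point of charge $0$. We may move the base point out of the cluster, because (5.1) shows that $H^\circ_\sigma$ also obeys Lemma 4.2(c).

Next, $Z/(Z_{\rm out}Z_{\mathcal C})\to1$. To see this, label the points so that the cluster is a union of pairs $\{2r-1,2r\}$. Lemmas 4.2(d) and 4.4 give $I/(I_{\rm out}I_{\mathcal C})\to1$. Meanwhile $I/Z$ is the conditional expectation of $n^{L(\pi)}$. By the Markov property, it tends to $I_{\rm out}I_{\mathcal C}/(Z_{\rm out}Z_{\mathcal C})$.

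Lemma 4.4 and Carathéodory convergence now give
$$M_{T-}=\omega\,\frac{\Phi_{\sigma|\rm out}}{Z_{\rm out}}\,\frac{\Phi_{\sigma|\mathcal C}}{Z_{\mathcal C}}.$$
When $u$ is in the cluster, $\omega$ is exactly its contribution to the weights (5.1) of the outer chords. By induction and the Markov property, $M_{T-}$ is the conditional expectation of the integrand of $H^\circ_\sigma$. Take expectations. ∎

**Corollary 5.2.** *The bound (5.2) holds for all $\kappa\in(4,8)$. For one interior point, $H_\sigma=\Phi_\sigma$ whenever $|\operatorname{Re}a-q|<\frac14$.*

*Proof.* Work in $\mathbb D$ with $z=0$, and close the chords by the pairing $\{1,2\},\{3,4\},\dots$. Let $j\le k$ be the number of resulting loops around $z$. Summing over their orientations gives, for $a\in[0,2q]$,
$$w(a)^{-k}\sum_\sigma c_\sigma\Phi_\sigma=\int n^{L(\pi)}\,w(a)^{j-k}\,\mathrm{CR}(z,\Omega)^{-\lambda(a)}\,d\nu.$$
By (2.1), the right side is the Laplace transform, in the variable $\lambda$, of a positive measure. The left side is analytic in $\lambda$ on $(\lambda(q),\lambda_1)$. By Landau's theorem the transform converges for $\lambda<\lambda_1$. Lemma 4.1 then gives (5.2), and the identity $H_\sigma=\Phi_\sigma$ extends analytically. ∎

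Let $\mathcal A$ be the set of $(a,a')$ with $(\operatorname{Re}\lambda(a))_++(\operatorname{Re}\lambda(a'))_+<\Lambda$.

**Proposition 5.3.** *$F_\Omega(z,u)$ extends holomorphically to $\mathcal A$. When the hyperbolic distance $d$ between $z$ and $u$ is at least $d_0>0$,*
$$|F_\Omega|\le C\,\mathrm{CR}(z)^{-\operatorname{Re}\lambda(a)}\,\mathrm{CR}(u)^{-\operatorname{Re}\lambda(a')}.\tag{5.3}$$
*Hence $H_\sigma(z,u)$ is holomorphic on $\mathcal A$, and is $\lesssim Z$ locally uniformly in distinct $z,u\in\mathbb D$. For $a\in[0,2q]$ and $a'=t/2$, it equals $\Phi_\sigma(z,u)$.*

*Proof.* Write $F_\Omega=f(d)\,\mathrm{CR}(z)^{-\lambda(a)}\mathrm{CR}(u)^{-\lambda(a')}$. Take $\Omega=\mathbb R\times(0,\pi)$, with the two points at $\pm L+i\pi/2$. Run the $\mathrm{SLE}_\kappa(\kappa-6)$ exploration of the CLE from $0$ until it leaves the unit half-disc. Then complete the loop being traced, which adds an SLE chord. The resulting compact set does not depend on $L$.

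Let $X$ be the weight of this loop, times the ratio of the new to the old value of $\mathrm{CR}(z)^{-\lambda(a)}\mathrm{CR}(u)^{-\lambda(a')}$. Let $\mathcal E$ be the event that $z,u$ stay in one component, and $d'$ their new distance. Consider the equation
$$f(d)=\mathbb E[Xf(d');\mathcal E]+\mathbb E[X;\mathcal E^c].\tag{5.4}$$

By (T2) and Hölder's inequality, $X$ has a moment of order greater than $1$, uniformly in $L$. As $L\to\infty$, $X\to1$. Also $\limsup\mathbb P[\mathcal E]<1$, because the chord may hit the top of the strip. So $\mathbb E[|X|;\mathcal E]\le1-c$ for $d\ge d_1-1$, for some $d_1$. For $d\in[d_0,d_1]$, the increment $d'-d$ is bounded below by a positive random variable.

For large $A$, the linear part of (5.4) is therefore a contraction in the norm $\sup_{d\ge d_0}|f(d)|e^{A\min(d,d_1)}$. So (5.4) has a unique bounded solution, holomorphic on $\mathcal A$. Taking $a=a'=0$ shows that iterating the exploration separates the points almost surely. For real charges in the range of (1.1), the Neumann series is thus the absolutely convergent expansion of $F_\Omega$ by number of steps. This proves (5.3), and (5.2) gives the bound on $H_\sigma$.

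It remains to show that, for $a\in[0,2q]$ and $a'=t/2$, the ray integral with $k=0$ solves (5.4). It obeys (5.3) by Lemma 4.1. Let $\vartheta_1,\vartheta_2$ be the two ends of the loop being traced. By Lemma 4.2(d), $\sum_\sigma c_\sigma\Phi_\sigma/(nZ)$ is the average of a smooth function against the $\mathrm{Beta}(1-t,1-t)$ law on $(\vartheta_1,\vartheta_2)$. Here we used $\mathrm B(1-t,1-t)=nB$. This average is smooth up to $\vartheta_1=\vartheta_2$, where it equals the ray integral with $k=0$.

The gap $\vartheta_2-\vartheta_1$ has Bessel dimension $3-8/\kappa>1$, so its equation has no local time term. By Itô's formula and Lemma 4.2(b), the average is a bounded martingale until the exploration leaves the half-disc. Proposition 5.1 with $k=1$ then gives (5.4). Hence $H_\sigma=H^\circ_\sigma=\Phi_\sigma$. ∎

**Lemma 5.4 (merging points).** *For small complex $a,a'$, and $z,u$ in a compact subset of $\mathbb D$,*
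$$|H_\sigma(z,u)|\lesssim Z\,|u-z|^{\operatorname{Re}(\kappa aa')-C|\operatorname{Im}(a+a')|^2}.\tag{5.5}$$
*For small real $a,a'$, there are a number $c_0(a,a')$ and a sequence $T_j\to\infty$ such that, in every marked domain and for small $r_0$,*
$$\frac1{T_j}\int_{e^{-T_j}}^{r_0}r^{-\kappa aa'}H_\sigma(z,z+r)\frac{dr}r\longrightarrow c_0(a,a')\,H_\sigma(z;a+a').\tag{5.6}$$

*Proof.* Fix $\theta_1\in(0,\lambda_1)$, and define a real $\theta$ by $|w(a+a')|\,\mathbb E\rho^{-\theta}=1$. By (2.1),
$$\theta=\operatorname{Re}\lambda(a+a')+O(|\operatorname{Im}(a+a')|^2),$$
which is small. Put $r=|u-z|$ and $Y=r^{\operatorname{Re}(\lambda(a)+\lambda(a'))}\prod_\Omega|F_\Omega|$.

Suppose first that the component of $z$ has $\mathrm{CR}(z)<8r$. Then both conformal radii are $O(r)$. The two points are either separated or at hyperbolic distance bounded below. By (5.3),
$$Y\le C(r/\mathrm{CR}(z))^{\theta_1}+C(r/\mathrm{CR}(u))^{\theta_1}.$$

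Otherwise, follow the nested loops around $z$, with conformal radii $\rho_0>\rho_1>\cdots$, until the radius drops below $8r$. Use the previous bound and (2.1) at the last step. This gives
$$Y\le C\sum_m|w(a+a')|^m\,\mathbb E\big[(r/\rho_m)^{\theta_1};\rho_m\ge8r\big]=C\Big(\frac r{\rho_0}\Big)^\theta\sum_m\tilde{\mathbb E}\big[(r/\rho_m)^{\theta_1-\theta};\rho_m\ge8r\big].$$
Under the tilted law $\tilde{\mathbb P}$, $-\log\rho_m$ is a random walk with positive steps. Its renewal measure is bounded on unit intervals, so the last sum is bounded.

Integrate both estimates using (5.2). Since $\lambda(a+a')=\lambda(a)+\lambda(a')+\kappa aa'$, this gives (5.5).

For real charges, $r^{-\kappa aa'}F_{\mathbb D}(0,r)$ is bounded near $r=0$. Choose $T_j$ along which its logarithmic averages converge, and call the limit $c_0$. By conformal covariance, the limit in a domain $\Omega$ is $c_0\,\mathrm{CR}(z,\Omega)^{-\lambda(a+a')}$. Dominated convergence gives (5.6). ∎

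## 6. A representation on the sphere

Take Jordan domains $U_i\Subset V_i$, where the $V_i$ have disjoint closures. Suppose the $U_i$ cover the marked points, and each contains either one of them or two with charges in $\mathcal A$. Perform the explorations (T4) simultaneously, leaving marked domains $O_i\supset U_i$.

**Proposition 6.1.** *For charges satisfying (1.1), the expectation (1.2) converges absolutely, and*
$$F=\mathbb E\Big[\sum_{\sigma=(\sigma^i)}A_\sigma\prod_i\frac{H_{\sigma^i}(O_i)}{Z(O_i)}\Big].\tag{6.1}$$
*The coefficient $A_\sigma$ depends only on the revealed configuration and on the total charge in each $U_i$. It is entire and $1$-periodic in these charges. Moreover $|A_\sigma|\le C^K$, with $K$ as in Lemma 3.1.*

*Proof.* By (T1) we may take each $\gamma_j$ inside the corresponding $V_i$. Given the revealed arcs and the chords in the other domains, the chords in $O_i$ have law proportional to $n^{\#\rm loops}\nu_{O_i}$. These positive conditional densities determine the joint law. It is therefore proportional to $n^{\#\rm loops}\prod_i\nu_{O_i}$, and its total mass is within a factor $C^K$ of $\prod_iZ(O_i)$.

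Averaging over the CLEs between the chords gives the factors $F_\Omega$. The fully revealed loops give at most $K$ bounded non-trivial weights. Each loop made of chords and revealed arcs has total weight
$$n\,w(a_\gamma)=\sum_{\rm orientations}\exp2\pi i\Big(\sum_ja_j\,\mathrm{wind}(\gamma,z_j)-q\,\mathrm{turn}(\gamma)\Big),$$
where $\mathrm{turn}(\gamma)=\pm1$ is its orientation.

The orientations are encoded by signs, with $\sigma=+1$ where a chord starts. To separate the chords from the revealed arcs, redraw these finitely many non-crossing loops as disjoint smooth simple loops. Draw each $O_i$ as a rectangle with its marked points on the bottom side. Winding and turning numbers are additive along arcs. A chord contributes (5.1), times factors that depend only on its separate endpoints and their signs. Collect all remaining factors into $A_\sigma$. This gives (6.1).

Up to the mass ratio above, $A_\sigma$ is a ratio of products of $O(K)$ loop and chord weights. The stated properties follow. The same computation with absolute values converges by (5.2), (5.3) and Lemma 3.1. ∎

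By adding points of charge $0$, we assume from now on that $N$ is as large as needed. In particular (1.1) has solutions with all charges small.

Take one point in each $U_i$, and replace $H$ by $\Phi$ in (6.1), using Corollary 5.2. By Lemmas 3.1 and 4.1, this extends $F$ holomorphically to all admissible charges with $\sum a_j+\ell=2q$. The extension is continuous in the positions. That set of charges is convex. By the identity theorem, the extension is independent of the $U_i,V_i$, is Möbius covariant, and is unchanged by adding charges $0$.

The version of (6.1) with two points $z,u$ in one domain also extends analytically. It holds for small complex $(a,a')$. It also holds for $a\in[0,2q]$ and $a'\in[q,t/2]$, a set contained in $\mathcal A$. At $a'=t/2$, Proposition 5.3 replaces $H_\sigma(z,u)$ by $\Phi_\sigma(z,u)$. The resulting identity then extends to all admissible $a$.

## 7. The degenerate insertion is a polynomial

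**Proposition 7.1.** *If $\ell<0$, then $F=0$. If $\ell=0$, then $F=c(a)\prod_{i<j}|z_i-z_j|^{\kappa a_ia_j}$, where $c$ is holomorphic and*
$$c(a,\tfrac t2,\dots)=\tau(a)\,c(a+\tfrac t2,\dots).\tag{7.1}$$

*Proof.* Take charges $a_j$ at $z_j$ and $t/2$ at $u$, with $\sum a_j+\frac t2+\ell=2q$. Let $U$ be a Jordan domain containing $z_j$, with no other $z_i$ in its closure. By Section 6 and Lemmas 3.1 and 4.2(a), for $u\in U$ the function $F$ is the value at $v=u$ of
$$G(u,\bar v)=(u-z_j)^{a_j}(\bar v-\bar z_j)^{a_j}\Psi_j(u,\bar v).$$
Here $\Psi_j$ is holomorphic in $(u,\bar v)$ for $u,v\in U$. The same holds for a domain containing no marked point, by adding a charge $0$. The germ of $G$ at a diagonal point is determined by its diagonal values, so it does not depend on $U$.

Fix $v$ not collinear with two marked points. Consider the germ at $u=v$ of
$$g(u)=G(u,\bar v)\prod_j(u-z_j)^{-a_j}.$$
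Every segment starting at $v$ has a convex neighbourhood $U$ as above, and $g$ extends holomorphically to it. Intersections of these neighbourhoods are connected, so $g$ is entire.

Now use a Jordan domain containing $v$ and $\infty$ and no marked point. Möbius covariance gives $G=O(|u|^{-2h})$ at infinity. Since $2h+\sum a_j=-\ell$, we get $g(u)=O(|u|^\ell)$. Thus $g$ is a polynomial of degree at most $\ell$.

If $\ell<0$, then $G=0$. By (4.4), the correlation with charge $a_j+\frac t2$ at $z_j$ and no point $u$ vanishes. So $F=0$ on an open set of charges, hence everywhere.

If $\ell=0$, then $\Psi_j(u,\bar v)\prod_{i\ne j}(u-z_i)^{-a_i}$ does not depend on $u$. Differentiate at $u=v=z_j$, use (4.4), and rename $a_j+\frac t2$ as $a_j$. This gives
$$\partial_{z_j}F=\frac\kappa2\sum_{i\ne j}\frac{a_ia_j}{z_j-z_i}\,F$$
for an open set of charges. By analyticity it holds for all admissible charges, in the sense of distributions. For real charges $F$ is real, so the conjugate equation also holds. These equations give the product formula. The first relation in (4.4) gives (7.1). ∎

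## 8. The normalisation

**Proposition 8.1.** *For $\ell=0$, $c(a)=\prod_j\mathcal N(a_j)/\mathcal N(2q)$.*

*Proof.* **Step 1: $c$ factorises.** Insert (5.6) into (6.1), with domination by (5.5). For small real $a,a'$,
$$c(a,a',\dots)=c_0(a,a')\,c(a+a',\dots).$$
We have $c>0$ when all charges are non-negative, since all loop weights are then positive. Hence $c_0$ is analytic near $(0,0)$, and $c_0(a,0)=c_0(0,a')=1$. Define $\mathcal M$ near $0$ by $\mathcal M(0)=1$ and $(\log\mathcal M)'(a)=-\partial_{a'}c_0(a,0)$.

Consider $c/\prod_j\mathcal M(a_j)$ for small charges, with an extra point of charge $0$. Its derivative vanishes in the direction that moves charge from any $z_j$ to the extra point. Subtracting two such derivatives shows that it is a constant $c_*>0$. This constant does not depend on $N$.

Put $b=(2q-a)/M$ with $M$ large. The formula $\mathcal M(a)=c(a,b,\dots,b)/(c_*\mathcal M(b)^M)$ extends $\mathcal M$ holomorphically to all admissible $a$. Then $c=c_*\prod_j\mathcal M(a_j)$ everywhere.

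**Step 2: a shift equation**, as in [Te]. By (7.1),
$$\mathcal M(a)\,\mathcal M(\tfrac t2)=\tau(a)\,\mathcal M(a+\tfrac t2).$$
In particular $\mathcal M(t/2)\ne0$. The function $\mathcal N$ satisfies the same equation, and has no zeros or poles at admissible charges. So $P=\mathcal M/\mathcal N$ satisfies $P(a+\frac t2)=P(\frac t2)P(a)$ and extends to an entire function. For each $s$, the function $a\mapsto P(a)P(s-a)$ has period $t/2$.

**Step 3: growth.** Take $s$ real and close to $2q$. Use three points with $|z_1-z_2|=1$ and charges $a$, $s-a$, $2q-s$. Let $|\operatorname{Re}a-q|\le t/4$ and $y=\operatorname{Im}a$. The expectation (1.2) is holomorphic in $a$ there, so it agrees with our extension.

We have $\operatorname{Re}\lambda(a)=\lambda(\operatorname{Re}a)-\kappa y^2/2$. Lavrentiev's inequality for disjoint domains gives $\mathrm{CR}(z_1,D_1)\,\mathrm{CR}(z_2,D_2)\le1$. So only the weights $w$ grow with $y$, and $|F|\le Ce^{4\pi|y|}$. By Stirling's formula,
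$$|P(a)P(s-a)|\le C(1+|y|)^Ce^{2\pi(1+1/t)|y|}.$$
Since $t<1$, this rate is less than $4\pi/t$, the rate of the first Fourier mode. Hence $P(a)P(s-a)$ is constant in $a$.

This holds for an interval of $s$, so $P'/P$ is constant and $P$ is an exponential. As $\sum a_j=2q$, $c$ is a constant multiple of $\prod_j\mathcal N(a_j)$. Finally, $F=1$ for the charges $(0,0,2q)$, which fixes the constant. ∎

## 9. The Liouville potential

The integral in (1.3) converges and is holomorphic for admissible charges. Indeed $\kappa\operatorname{Re}a_j>-2$. Moreover, using $|x-x'|\le(1+|x|)(1+|x'|)$, the integrand is bounded by a product of functions that are $O(|x_r|^{-4})$ at infinity.

Let $\hat F$ be $F$ divided by $\mathcal N(2q)^{-1}\prod_j\mathcal N(a_j)\prod_{i<j}|z_i-z_j|^{\kappa a_ia_j}$. We prove (1.3) for all admissible charges, by induction on $\ell$. The case $\ell=0$ is Propositions 7.1 and 8.1.

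Let $\ell\ge1$. By analyticity we may take all $a_j$ real and small. Add a point $x$, and define
$$g(x)=\partial_s\hat F(x,z_1,\dots,z_N;\,s,a_1-s,a_2,\dots,a_N)\big|_{s=0},$$
$$\varrho(x)=\prod_j|x-z_j|^{\kappa a_j}\,\hat F(x,z_1,\dots,z_N;\,1,a_1,\dots,a_N).$$
The correlation in $\varrho$ has $\ell-1$ in place of $\ell$, so it is known by induction. In particular $\varrho=O(|x|^{-4})$ at infinity, and $\varrho=O(|x-z_j|^{\kappa a_j})$ near $z_j$. We establish three properties of $g$.

*The Laplacian.* Differentiate (6.1) in $s$. Unless the derivative falls on the factor containing $x$, the resulting term is independent of $x$, by Lemma 4.3(b). The coefficients $A_\sigma$ are the same for charges $0$ and $1$ at $x$. The normalising factor contributes only harmonic terms. So (4.5) gives, in the sense of distributions away from the $z_j$,
$$\partial_x\partial_{\bar x}g=-\kappa q\,\mathcal N(1)\,\varrho=-\frac{\pi\kappa\mu}2\,\varrho.$$

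*Near a marked point.* Put $x$ and $z_j$ in the same domain $U_i$, and let $r=|x-z_j|$. By (5.5), $|\hat F|\le Cr^{-C|s|^2}$ for small complex $s$. Cauchy's estimate on the circle $|s|=(\log\frac1r)^{-1/2}$ gives
$$g(x)=O\big((\log\tfrac1r)^{1/2}\big).$$

*At infinity.* By Möbius covariance, $|x|^{2\lambda(s)}F$ is bounded as $x\to\infty$, uniformly for small complex $s$. The normalising factor behaves like $|x|^{\kappa s(2q-\ell-s)}$. So $|x|^{-\kappa\ell s}\hat F$ is bounded, and
$$g(x)=\kappa\ell\,\hat F(z;a)\log|x|+O(1).$$

Now consider
$$g(x)+\kappa\mu\int_{\mathbb C}\log|x-y|\,\varrho(y)\,d^2y.$$
By the first property it is harmonic away from the $z_j$. By the second, its singularities there are removable. A harmonic function on $\mathbb C$ of the form $c\log|x|+O(1)$ at infinity has $c=0$. The third property therefore gives
$$\ell\,\hat F(z;a)=-\mu\int_{\mathbb C}\varrho(x)\,d^2x.$$
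Substituting the induction hypothesis for $\varrho$ gives (1.3). Together with Propositions 6.1 and 7.1, this proves Theorem 1. ∎

**A consistency check.** For three points, $F/\prod_jw(a_j)$ depends only on the $\lambda(a_j)$. The charges $a_1=q\pm\frac12$ have the same $\lambda$ and the same $w$. So the continuation of (1.3) with $\ell=1$ to $a_1=q-\frac12$ should agree with the case $\ell=0$ at $a_1=q+\frac12$. The pole of the integral meets a zero of $\mathcal N$, and agreement amounts to $-\pi t\mu\,\Gamma(1-\frac1t)=\Gamma(1+\frac1t)$. This is the value of $\mu$ found above.
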